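\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{set-up}[thm]{Set-up}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\HO}{HO}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\bas}{\mathrm{bas}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
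\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\fkg}{\mathfrak{g}}
\newcommand{\fkp}{\mathfrak{p}}
\newcommand{\fku}{\mathfrak{u}}
\newcommand{\ra}{\rightarrow}

\begin{document}
\title{Nowhere density of Hodge--Tate periods and of Hecke orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a de Rham $G$-local system of minuscule type on a smooth rigid analytic variety over a $p$-adic field. We prove that the Hodge--Tate periods of a quasi-compact family of dimension less than that of the flag variety remain nowhere dense after saturation by $G(\Q_p)$.
We deduce that the full Hecke orbit of a subvariety of positive codimension is $p$-adically nowhere dense in the basic locus of a Shimura variety. This holds at every prime if the Shimura variety is compact or of abelian type, and at almost every prime in general.
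\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $C$ be the completion of an algebraic closure of $\Q_p$.

Katz and Oort asked whether there is an abelian variety over $\overline{\Q}$ that is isogenous to no Jacobian. The works of Chai and Oort \cite{Chai-Oort}, Tsimerman \cite{Tsimerman}, and Masser and Zannier \cite{Masser-Zannier} show, more generally, that the Hecke translates of a proper subvariety of a Siegel modular variety never exhaust the algebraic points.
A folklore conjecture predicts a $p$-adic strengthening: the Hecke orbit of a subvariety of positive codimension in a Shimura variety $S$ of Hodge type should be nowhere dense in $S(C)$ (see \cite[\S 1]{Fu}). The theorem of Maulik and Poonen \cite{Maulik-Poonen} gives related statements for points and for subvarieties with extra endomorphisms. Fu \cite{Fu} proves the conjecture for Shimura varieties uniformized by products of Drinfeld spaces, where the relevant $p$-adic group acts properly on the period domain.

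In this article we prove the analogue of the conjecture for Hodge--Tate periods, for arbitrary groups and arbitrary analytic families. Let $K$ be a finite extension of $\Q_p$, let $G$ be a connected reductive group over $\Q_p$, and let $\mu$ be a minuscule cocharacter with flag variety $\Fl$. Let $X$ be a smooth rigid analytic variety over $K$ and let $X_\infty\ra X$ be a de Rham torsor of type $\mu$ under a compact open subgroup of $G(\Q_p)$ (Subsection~\ref{subsection:torsors}). It has a Hodge--Tate period map $\pi_{\HT}\colon X_\infty(C)\ra \Fl(C)$.

\begin{thm}[cf.~Theorem~\ref{thm:no generic limit}]\label{thm:main}
Let $Z\ra X_C$ be a morphism from a quasi-compact rigid analytic variety over $C$, and set $Z_\infty:=Z\times_XX_\infty$. If $\dim Z<\dim\Fl$, then
\[
 G(\Q_p)\cdot\pi_{\HT}\bigl(Z_\infty(C)\bigr)
\]
is nowhere dense in $\Fl(C)$.
\end{thm}

We now describe the consequences for Hecke orbits. Let $S$ be a Shimura variety of neat level, and fix an embedding of its reflex field into $C$. For a closed subvariety $Z\subset S_C$, let $\HO(Z)\subset S(C)$ be the union of the images of $Z(C)$ under all finite adelic Hecke correspondences, including those at $p$. Let $S^{\bas}\subset S(C)$ be the basic locus. It is open and meets every connected component (Section~\ref{section:applications}).

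\begin{thm}\label{thm:Hecke}
Assume that $S$ is proper, or that $S$ is of abelian type, or that $p$ lies outside a finite set depending on $S$. If $\dim Z<\dim S$, then $\HO(Z)\cap S^{\bas}$ is nowhere dense in $S^{\bas}$. In particular, every connected component of $S_C$ contains a nonempty $p$-adic open set disjoint from $\HO(Z)$.
\end{thm}

\begin{cor}\label{cor:algebraic points}
Let $S$ be any Shimura variety and let $Z\subset S_{\overline{\Q}}$ be a closed subvariety with $\dim Z<\dim S$. Then there is a Zariski dense set of Hodge generic points of $S(\overline{\Q})$, of bounded degree over $\Q$, none of which lies in the Hecke orbit of $Z$.
\end{cor}

For Siegel modular varieties the corollary is due to Masser and Zannier \cite{Masser-Zannier}. Their bound on the degree is independent of $Z$, whereas ours is not.

\begin{rem}
Theorem~\ref{thm:Hecke} contains the nowhere density theorem of \cite{Fu}, where every point is basic, and it includes the exceptional Shimura varieties. It does not prove the whole conjecture for $S(C)$: we obtain nothing on the non-basic Newton strata, where $\pi_{\HT}$ has fibers of positive dimension.
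\end{rem}

\medskip

Let us explain how Theorem~\ref{thm:main} is proved.
The group $G(\Q_p)$ does not act properly on $\Fl$, and limits of translates of $Z$ need not be analytic. A toy example is the curve $x+y=1$ in $\mathbb{G}_m^2$. Its images under the $p^k$-th power maps accumulate on the set $\{(x^\sharp,(1-x)^\sharp)\mid x\in C^\flat\}$. Tilting is used in this way by Xie \cite{Xie} to study lifts of Frobenius. For a group of higher rank, several unrelated powers of Frobenius intervene at once.

Suppose that the theorem fails, and set $d=\dim Z$ and $n=\dim\Fl$. Then some sequence $\gamma_i\pi_{\HT}(z_i)$ converges, in an ultrapower of $C$, to a point whose field of definition has a value group of rational rank $n+1$. On the other hand, the tilted coordinates of $(z_i)$ are approximated by a field $L$ of transcendence degree at most $d+1$ over $\mathbb{F}_p$. We show that the limit point is defined over the field generated by all the nonstandard Frobenius twists of $L$. A counting argument bounds the rational rank of this field by $d+1$ (Lemma~\ref{lem:twists}), which is a contradiction.

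To recover the limit point from $L$, we follow one step of the Hodge filtration along the iterates of Frobenius on an $F$-isocrystal. The $F$-isocrystal is supplied by the relative $p$-adic monodromy theorem of Du \cite{Du}. Outside finitely many transitions, Frobenius is close to a diagonal matrix, and we must check that the errors do not grow during an unbounded number of steps (Proposition~\ref{prop:crossing}). This rests on a description of all the degenerations of a generic point under $G(\Q_p)$ (Proposition~\ref{prop:degeneration}).

Several ingredients have a history. The contracting action of $G(\Q_p)$ on $\Fl$ is exploited by Scholze \cite{Scholze-torsion}. Nonstandard Frobenius maps on valued fields are studied by Hrushovski \cite{Hrushovski}, and Lemma~\ref{lem:twists} is a form of Abhyankar's inequality in difference algebra. Lemma~\ref{lem:descent} is the principle behind the duality of local Shimura towers (cf.~\cite[Lecture 23]{SW}).

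\medskip

Section~\ref{section:periods} recalls Hodge--Tate periods and states the results that we quote. Section~\ref{section:ultrapowers} treats ultrapowers, and Section~\ref{section:generic} treats generic points of flag varieties. Theorem~\ref{thm:main} is proved in Section~\ref{section:main}, and the applications in Section~\ref{section:applications}.

\medskip
\noindent
\textbf{Notation.}
We set $F:=C^\flat$, fix $\varpi\in F$ with $\varpi^\sharp=p$, and set $\xi:=p-[\varpi]$. The symbols $\theta$ and $t$ have their usual meaning. Valuations are normalized by $v(p)=v(\varpi)=1$, and $\lvert\,\cdot\,\rvert=p^{-v}$. The letter $\Omega$, with or without decoration, denotes a complete algebraically closed extension of $C$. We write $\FF_\Omega$ for the Fargues--Fontaine curve of $\Omega^\flat$ and $\infty$ for the point defined by $\Omega$.

\section{Hodge--Tate periods}\label{section:periods}

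\subsection{Review of modifications of $G$-bundles}

Let $G$ be a connected reductive group over $\Q_p$ with Lie algebra $\fkg$, and let $\mu$ be a minuscule cocharacter over $\overline{\Q}_p$. Let $P_\mu$ be the parabolic subgroup on whose Lie algebra $\mu$ has nonnegative weights, and let $\fku\subset\fkg_{\overline{\Q}_p}$ be the space of weight $-1$. Set $\Fl:=G/P_\mu$ and $n:=\dim\Fl$. We identify $\fku$ with the big cell of $\Fl$ by the exponential.

For $y\in\Fl(\Omega)$, choose a lift $u\in G(B_{\dR}^+(\Omega))$. For a representation $V$ of $G$, set
\[
 \Xi_y(V):=u\,\mu(\xi)^{-1}\bigl(V\otimes B_{\dR}^+\bigr).
\]
Modifying the trivial bundle at $\infty$ by these lattices gives a $G$-bundle $\calE_y$ on $\FF_\Omega$. For a $\Q_p$-rational character $\chi$ of $G$, the line bundle $\calE_y(\chi)$ has degree $\langle\chi,\mu\rangle$. We call $y$ \emph{basic} if $\calE_y(\fkg)$ is semistable.

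We use the classification of vector bundles on $\FF_\Omega$ \cite{FF} and the following facts.
\begin{itemize}
 \item Isomorphism classes of $G$-bundles on $\FF_\Omega$ do not depend on $\Omega$, and the trivial bundle has automorphism group $G(\Q_p)$. For a basic bundle, the slopes are given by a rational cocharacter of the split center of $G$ \cite{Fargues}.
 \item The modifications at $\infty$ of a $G$-bundle of a given minuscule type are parametrized by a flag variety of its fiber at $\infty$ \cite[Proposition 19.4.2]{SW}.
 \item The basic locus is open in the Berkovich space of $\Fl$ \cite[Theorem 7.4.5]{KL}.
\end{itemize}

Since the trivial bundle is a modification of $\calE_y$, it defines a point $\dR(y)$ in a flag variety of the fiber of $\calE_y$ at $\infty$.

\begin{lem}\label{lem:descent}
Let $\Omega\subset\Omega'$, let $y\in\Fl(\Omega')$, and let $\beta\colon\calE_y\cong\calF_{\Omega'}$, where $\calF$ is a $G$-bundle on $\FF_C$. If $\beta(\dR(y))$ is $\Omega$-rational, then $y$ and $\beta$ are defined over $\Omega$.
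\end{lem}

\begin{proof}
The point $\beta(\dR(y))$ defines a modification of $\calF_\Omega$. The modified bundle is trivial over $\Omega'$ and hence over $\Omega$. Its trivializations over the two fields form the same $G(\Q_p)$-torsor. The pair $(y,\beta)$ is determined by the modification together with one of these trivializations.
\end{proof}

Replacing $G$ by a quotient through which it acts on $\Fl$, we may assume the following when proving Theorems~\ref{thm:main} and \ref{thm:Hecke}.

\begin{set-up}\label{set-up:adjoint}
The group $G$ is adjoint and $\mu$ is nontrivial on every $\Q_p$-simple factor. We let $V\subset\bigwedge^n\fkg$ be the smallest subrepresentation over $\Q_p$ such that $V_{\overline{\Q}_p}$ contains the line $\bigwedge^n\fku$, and we set $h:=\dim V$.
\end{set-up}

The representation $V$ is faithful. The smallest weight of $\mu$ on $V$ is $-n$, with multiplicity one. Hence
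\begin{equation}\label{eq:line}
 \ell(y):=\text{the image of }\ \xi^n(V\otimes B_{\dR}^+)\ra\Xi_y(V)/\xi\,\Xi_y(V)
\end{equation}
is a line in the fiber of $\calE_y(V)$ at $\infty$. It is the image of $\dR(y)$ under the Pl\"ucker embedding, so it has the same field of definition as $\dR(y)$.

\subsection{De Rham torsors}\label{subsection:torsors}

Let $X$ be a smooth rigid analytic variety over $K$ and let $X_\infty\ra X$ be a pro-\'etale torsor under a compact open subgroup of $G(\Q_p)$. Each representation $V$ gives a local system $\mathbb{L}_V$. We call the torsor \emph{de Rham} if all the $\mathbb{L}_V$ are de Rham. In this case a point $x\in X_\infty(\Omega)$ determines the de Rham lattices
\[
 \bigl(D_{\dR}(\mathbb{L}_V)\otimes\calO\mathbb{B}_{\dR}^+\bigr)^{\nabla=0}_x\subset V\otimes B_{\dR}.
\]
The torsor is \emph{of type $\mu$} if these are always of the form $\Xi_y(V)$, and we then set $\pi_{\HT}(x):=y$. This defines a morphism to $\Fl$ from every affinoid perfectoid space over $X_{\infty,C}$.

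For an affinoid perfectoid pair $(R,R^+)$ over $C$, let $B^+(R)$ be the ring obtained by inverting $p$ in the $p$-adic completion of $W(R^{\flat+})[[\varpi]/p]$, the subring of $W(R^{\flat+})[p^{-1}]$ generated by $W(R^{\flat+})$ and $[\varpi]/p$. A \emph{$\varphi$-module} over $B^+(R)$ is a finite projective module $\calM$ with an isomorphism $\varphi^\ast\calM\cong\calM$.

\begin{thm}[Du, Guo--Yang]\label{thm:input}
Let $X_\infty\ra X$ be a de Rham torsor of type $\mu$ and let $V$ be a representation of $G$. Then $X_C$ has a pro-\'etale covering by affinoid perfectoid spaces $\Spa(R,R^+)$ over $X_{\infty,C}$ with the following property. There are a $\varphi$-module $\calM$ over $B^+(R)$ and a $\varphi$-equivariant isomorphism
\[
 V\otimes B^+(R)[t^{-1}]\cong\calM[t^{-1}]
\]
which identifies $\Xi_{\pi_{\HT}(x)}(V)$ with $\calM_x\otimes B_{\dR}^+$ at every geometric point $x$.
\end{thm}

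\begin{proof}
This combination of results is explained in \cite[\S 1]{Du}. By \cite[Theorem 1.4]{Du}, $\mathbb{L}_V$ is semistable at all classical points of an \'etale covering of $X$. After extending $K$ and refining the covering, its members have strictly semistable formal models \cite{Hartl}. By \cite[Theorem 1.1]{Guo-Yang}, the local system on each member is associated with a finite locally free log $F$-isocrystal (see also \cite{DLMS}). We evaluate the $F$-isocrystal and the comparison isomorphism on $A_{\mathrm{cris}}(R^+)$ and extend scalars to $B^+(R)$. The statement on lattices is the compatibility of this comparison with the de Rham comparison.
\end{proof}

\begin{thm}[{\cite[\S 11.1]{FF}, \cite[Lecture 13]{SW}}]\label{thm:phi modules}
The natural functor from $\varphi$-modules over $B^+(\Omega)$ to vector bundles on $\FF_\Omega$ is an equivalence. In particular, every such $\varphi$-module is the base change of an isocrystal over $\overline{\mathbb{F}}_p$.
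\end{thm}

\section{Preliminaries on ultrapowers}\label{section:ultrapowers}

\subsection{Limits}

Fix a nonprincipal ultrafilter $\calU$ on $\N$. For a set $A$, we write $A^\calU$ for its ultrapower, and we identify an element with a representing sequence $(a_i)$. An element of $\R^\calU$ is \emph{finite} if it is bounded by a real number. It then has a limit in $\R$, and it is \emph{infinitesimal} if this limit is zero. For $k,k'\in\Z^\calU$, we write $k\ll k'$ if $k'-k$ exceeds every integer. A subset of $\N^\calU$ is \emph{internal} if it is an ultraproduct of subsets of $\N$. A nonempty internal subset has a least element, so induction applies to conditions that are imposed index by index.

Let $C'$ be the ring of elements of $C^\calU$ of finite absolute value modulo those of infinitesimal absolute value, and write $\lim$ for the quotient map. Then $C'$ is a complete algebraically closed field with value group $\R$. The field $F'$ obtained from $F$ in the same way is the tilt of $C'$, and $\lim$ commutes with $x\mapsto x^\sharp$. Every sequence of $C$-points of a projective variety has a limit among the $C'$-points.

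\subsection{Limits in period rings}

For $r>0$, the Gauss norm on $B^b:=W(\calO_F)[p^{-1},[\varpi]^{-1}]$ is
\[
 \Bigl\lvert\sum_m[x_m]p^m\Bigr\rvert_r:=\sup_m\,\lvert p\rvert^m\lvert x_m\rvert^r.
\]
It is multiplicative and satisfies $\lvert\varphi(f)\rvert_r=\lvert f\rvert_{pr}$. For a compact interval $I\subset(0,\infty)$, let $B_I$ be the completion of $B^b$ for $\lvert\,\cdot\,\rvert_I:=\sup_{r\in I}\lvert\,\cdot\,\rvert_r$. The supremum is attained at an endpoint. We write $\lVert\,\cdot\,\rVert$ for $\lvert\,\cdot\,\rvert_1$, and extend it to fractions and, by taking the maximum of the entries, to matrices. The map $\theta\colon B_{[1,1]}\ra C$ does not increase norms.

The ring $B^+(C)$ maps to $B_I$ for $I\subset[1,\infty)$. For $f\in B^+(C)$, the sequence $\lVert\varphi^c(f)\rVert$ is nonincreasing and
\begin{equation}\label{eq:reduction}
 \lim_{c\to\infty}\lVert\varphi^c(f)\rVert=\lvert\overline{f}\rvert,
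\end{equation}
where $\overline{f}$ is the image of $f$ in the rational Witt vectors of the residue field. Indeed, this is clear for finite sums $\sum[x_m]p^m$, which are dense. The same statements hold over $C'$.

Call a sequence $(f_i)$ in $B_I$ \emph{convergent} if, for every real $\epsilon>0$, there is $m\in\N$ such that $\calU$-almost all $f_i$ are within $\epsilon$ of $(p[\varpi])^{-m}W(\calO_F)$. The homomorphism $W(\prod_i\calO_F)\ra W(\calO_{F'})$ defines $\lim f_i$ for sequences in $(p[\varpi])^{-m}W(\calO_F)$. It satisfies
\begin{equation}\label{eq:norm of limit}
 \lvert\lim f_i\rvert_r=\lim\lvert f_i\rvert_r,
\end{equation}
since only a bounded number of Teichm\"uller terms can exceed a given size. By continuity, $\lim$ extends to a ring homomorphism from convergent sequences to the ring $B_I$ of $F'$. It satisfies \eqref{eq:norm of limit} and commutes with $\varphi$ and $\theta$. We also apply $\lim$ to sequences with a fixed power of $t$ as denominator.

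\begin{lem}\label{lem:convergence}
If $I$ lies in the interior of $I'$, then every bounded sequence in $B_{I'}$ is convergent in $B_I$. If moreover $1\in I$ and all its members are divisible by $\xi^m$, then so is the limit.
\end{lem}

\begin{proof}
We may assume that $f_i\in B^b$ and $\lvert f_i\rvert_{I'}\leq 1$. Let $\eta>0$ be the distance from $I$ to the boundary of $I'$. Every term $[x]p^j$ of $f_i$ satisfies $\lvert[x]p^j\rvert_I\leq p^{-\eta\lvert v(x)\rvert}$. Up to a small error we may therefore discard the terms with $\lvert v(x)\rvert$ large. For the remaining terms, both $v(x)$ and $j$ are bounded below. This proves the first assertion. For the second, apply the first to the sequence $f_i/\xi^m$, which is bounded because Gauss norms are multiplicative.
\end{proof}

\subsection{Frobenius twists}

For $\Omega\subset C'$, set $\rk\Omega:=\dim_\Q v(\Omega^\times)$. Each $k\in\Z^\calU$ defines an automorphism $x\mapsto x^{p^k}$ of the field $F^\calU$.

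\begin{lem}\label{lem:twists}
Let $L\subset F^\calU$ be an algebraically closed subfield containing $\varpi$, of transcendence degree at most $d+1$ over $\mathbb{F}_p$. Let $\calL$ be the algebraic closure in $F^\calU$ of the compositum of the fields $L^{p^k}$ for $k\in\Z^\calU$. Let $\Omega\subset C'$ be the field whose tilt is the closure of
\[
 \{\lim x\mid x\in\calL,\ \lvert x\rvert\text{ finite}\}.
\]
Then $\rk\Omega\leq d+1$.
\end{lem}

\begin{proof}
The displayed set is an algebraically closed field containing $\varpi$, so its closure contains $F$ and $\Omega$ is well defined. Suppose that $x_1,\ldots,x_{d+2}\in\calL$ have finite valuations whose limits are linearly independent over $\Q$. Since $L$ is perfect, $L^{p^k}$ depends only on the class of $k$ in the torsion-free group $\Z^\calU/\Z$. Hence there are a subgroup $\Z^r\subset\Z^\calU$ meeting $\Z$ trivially and $m_0\in\N$ such that the $x_j$ are algebraic over the compositum of the $L^{p^k}$ with $k\in[-m_0,m_0]^r$.

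For $m\in\N$, consider the elements $x_j^{p^k}$ with $k\in[-m,m]^r$. Their valuations $p^kv(x_j)\in\R^\calU$ are linearly independent over $\Q$. To see this, divide a relation by $p^k$ for the largest $k$ that occurs, and take the limit. These elements are therefore algebraically independent over $\mathbb{F}_p$. They are algebraic over a compositum of $(2m+2m_0+1)^r$ twists of $L$, so
\[
 (d+2)(2m+1)^r\leq(d+1)(2m+2m_0+1)^r.
\]
This fails for large $m$.
\end{proof}

\section{Generic points of flag varieties}\label{section:generic}

For $y\in\Fl(C')$, let $\Omega_y\subset C'$ be the smallest complete algebraically closed extension of $C$ over which $y$ is defined. By Abhyankar's inequality, adjoining one element raises the rank by at most one. Hence $\rk\Omega_y\leq n+1$.

\begin{defn}
A point $y\in\Fl(C')$ is \emph{generic} if $\rk\Omega_y=n+1$.
\end{defn}

A generic point lies in the big cell, and its translates by $G(C)$ are generic. The next lemma is a variant of the fact that the non-basic strata of $\Fl$ have positive codimension (cf.~\cite[\S 4.2]{Caraiani-Scholze}). It holds for every reductive $G$.

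\begin{lem}\label{lem:generic is basic}
A generic point is basic.
\end{lem}

\begin{proof}
Let $y$ be generic. Choose a $G$-bundle $\calF$ on $\FF_C$ and an isomorphism $\beta_0\colon\calE_y\cong\calF_{\Omega_y}$. Suppose that the largest slope $\lambda$ of $\calF(\fkg)$ is positive, and choose a summand $\calO(\lambda)$. Its global sections are nilpotent. Write $\lambda=a/b$ in lowest terms, so that the sections over $C'$ form the space $B^{\varphi^b=p^a}$. This space surjects onto $C'$ under $\theta$ \cite{FF}. Choose a section $\sigma$ with $v(\theta(\sigma))\in\R\smallsetminus v(\Omega_y^\times)$, and set $\beta:=\exp(\sigma)\circ\beta_0$.

Let $\Omega$ be the field of definition of $\beta(\dR(y))$, so that $\rk\Omega\leq n+1$. By Lemma~\ref{lem:descent}, $\Omega$ contains $\Omega_y$ and $\sigma$ is defined over $\Omega$. Thus $\rk\Omega\geq n+2$, a contradiction.
\end{proof}

We now work in Set-up~\ref{set-up:adjoint}. Fix a maximal split torus $A\subset G$ and the parahoric group scheme $\calG$ of a special vertex in its apartment. Choose a lattice in $V$ that is a representation of $\calG$. It has a basis of $A$-weight vectors, which we use to identify $V$ with $\Q_p^h$. Then $\calG(\Z_p)$ acts through $\GL_h(\Z_p)$.

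\begin{prop}\label{prop:degeneration}
There is a finite subset $\Sigma\subset X_\ast(A)_\Q$ with the following property. Let $y\in\Fl(C)^\calU$ have generic limit, and let $\gamma\in G(\Q_p)^\calU$. Then there are $\nu\in\Sigma$ and a $\calG(\Z_p)$-translate $y'$ of $\lim\gamma y$ such that:
\begin{enumerate}
 \item The decomposition $V=\bigoplus_\lambda V_\lambda$ into $\nu$-weight spaces extends to a decomposition of $\calE_{y'}(V)$, in which the summand of index $\lambda$ is semistable of slope $\lambda$.
 \item The line $\ell(y')$ lies in the summand of smallest slope.
 \item If $\nu=0$, then $y'$ is generic.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a minimal $\Q_p$-parabolic subgroup containing $A$, with simple relative roots $\Delta$. Inside it, choose a Borel subgroup over $\overline{\Q}_p$ and a maximal torus containing $A$. We may assume that $\mu$ is a dominant cocharacter of this torus.

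The centralizer $Z_G(A)(\Q_p)$ is compact modulo $A(\Q_p)$. By the Cartan decomposition \cite{Haines-Rostami}, we can therefore write $\gamma=c_1mac_2$. Here $c_1,c_2\in\calG(\Z_p)^\calU$, the sequence $m$ lies in a compact subset of $Z_G(A)(\Q_p)$, and $a\in A(\Q_p)^\calU$ is such that $\lvert\alpha(a)\rvert^{-1}$ is finite for all $\alpha\in\Delta$. Since $\Delta$ is a basis of $X^\ast(A)_\Q$, we may move a bounded factor from $a$ to $m$ and assume that, for each $\alpha\in\Delta$, either $\alpha(a)=1$ or $\lvert\alpha(a)\rvert$ is infinite. Let $M$ be the standard Levi subgroup defined by the roots of the first kind, and let $\Fl_M:=M/(M\cap P_\mu)\subset\Fl$.

By compactness, $c_1$, $c_2$, and $m$ have limits in $G(\Q_p)$. In particular, $\lim c_2y$ is generic and lies in the big cell. The coordinates of the big cell are indexed by negative roots, and $a$ multiplies the coordinate of index $\alpha$ by $\alpha(a)$. This factor is $1$ if $\alpha$ is a root of $M$, and is infinitesimal otherwise. Thus $\lim ac_2y$ is obtained from $\lim c_2y$ by replacing the coordinates outside $M$ by zero. Forgetting a coordinate lowers the rank by at most one, so this is a generic point of $\Fl_M$. The same is true of
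\[
 y':=\lim mac_2y=(\lim c_1)^{-1}\lim\gamma y.
\]

By Lemma~\ref{lem:generic is basic} for $M$, the bundle $\calE_{y'}$ is induced from a basic $M$-bundle. Its slopes are given by the rational cocharacter $\nu$ of the split center of $M$ such that $\langle\chi,\nu\rangle=\langle\chi,\mu\rangle$ for all $\Q_p$-rational characters $\chi$ of $M$. This proves (1), and $\nu$ depends only on $M$.

The cocharacter $\nu$ is dominant, being the average of $\mu$ under the Weyl group of $M$ and the Galois action on the based root datum. The line $\bigwedge^n\fku$ is the lowest weight line of an irreducible representation $W$, so it has the smallest $\nu$-weight in $W$. Now $V_{\overline{\Q}_p}$ is the sum of the Galois conjugates of $W$, and these have the same $\nu$-weights because $\nu$ is defined over $\Q_p$. Hence the $\mu$-weight $-n$ occurs only in the $V_\lambda$ with $\lambda$ smallest. This gives (2) by \eqref{eq:line}.

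Finally, the sum of the positive roots outside $M$ is a $\Q_p$-rational character of $M$. If $\nu=0$, it pairs to zero with $\mu$, and so does each of these roots. Then $\Fl_M=\Fl$, which gives (3).
\end{proof}

\section{Hodge--Tate periods of a quasi-compact family}\label{section:main}

\subsection{Statement of the theorem}

We keep the notation of Theorem~\ref{thm:main} and Set-up~\ref{set-up:adjoint}.

\begin{thm}\label{thm:no generic limit}
If a sequence in $G(\Q_p)\cdot\pi_{\HT}(Z_\infty(C))$ has a generic limit, then $\dim Z\geq n$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the set in question is dense in a ball of the big cell with center $(c_1,\ldots,c_n)$. Choose large real numbers $r_1,\ldots,r_n$ such that $1,r_1,\ldots,r_n$ are linearly independent over $\Q$, and choose rational numbers $r_{j,i}\to r_j$. For each large $i$, the conditions $v(x_j-c_j)=r_{j,i}$ define a nonempty open subset of the ball. Picking a point of our set in each of them gives a sequence with generic limit. This contradicts Theorem~\ref{thm:no generic limit}.
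\end{proof}

The proof of Theorem~\ref{thm:no generic limit} occupies the remainder of the section. Let $y_i\in G(\Q_p)\,\pi_{\HT}(z_i)$ have generic limit. Since $Z$ is quasi-compact and $\calU$ is an ultrafilter, we may assume the following: $X$ is affinoid, $Z$ is affinoid of dimension $d$, and the $z_i$ are $C$-points of $Z\times_{X_C}\Spa(R,R^+)$ for a single pair $(R,R^+)$ as in Theorem~\ref{thm:input}. We write $z=(z_i)$.

\subsection{The scales of $z$}

Choose a finite map $C\langle T_1,\ldots,T_d\rangle\ra\calO(Z)$, and let $\Omega_0\subset C'$ be the complete algebraically closed field generated by $C$ and the $\lim T_j(z)$. Since $\Spa(R,R^+)$ is pro-\'etale over $X_C$, the homomorphism $\lim z\colon R\ra C'$ takes values in $\Omega_0$. Choose $\tau_j\in F^\calU$ with $\tau_j^\sharp=T_j(z)$, and let $L$ be the algebraic closure of $\mathbb{F}_p(\varpi,\tau_1,\ldots,\tau_d)$ in $F^\calU$. By the tilting correspondence, the limits of elements of $L$ are dense in $\Omega_0^\flat$. Setting $\calO_L:=L\cap\calO_F^\calU$, we obtain
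\begin{equation}\label{eq:approximation}
 x(z)\in\calO_L+\varpi^m\calO_F^\calU\quad\text{for all $x\in R^{\flat+}$ and $m\in\N$}.
\end{equation}
Let $\Omega\supset\Omega_0$ be the field attached to $L$ in Lemma~\ref{lem:twists}. We will find a generic point of $\Fl$ defined over $\Omega$.

For $k\in\N^\calU$, define
\[
 \rho_k\colon R^{\flat+}\ra\calO_{F'};\quad x\mapsto\lim x(z)^{p^k}.
\]
Its image lies in $\Omega^\flat$ by \eqref{eq:approximation}. It induces a map $B^+(R)\ra B^+(C')$, namely $f\mapsto\lim\varphi^k(f)(z)$. We set $\calM^{(k)}:=\rho_k^\ast\calM$.

The group $v(L^\times)$ has finite rational rank, hence finitely many archimedean classes. So there are elements
\[
 1=k_0\ll k_1\ll\cdots\ll k_s
\]
of $\N^\calU$ such that every finite positive element of $v(L^\times)$ is comparable, up to real factors, to some $p^{-k_j}$. We call these the \emph{scales}, and we set $k_{s+1}:=\infty$. Let $\calO_j$ be the localization of $\calO_L$ at the prime ideal
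\[
 \fkp_j:=\{x\in\calO_L\mid p^{k_j}v(x)\text{ is not infinitesimal}\}.
\]
Its residue field $\kappa_j$ is algebraically closed. Since $\varpi\in\fkp_j$, \eqref{eq:approximation} gives a homomorphism $\pi_j\colon R^{\flat+}\ra\kappa_j$.

For $k_j\leq k\ll k_{j+1}$, the map $\psi_k\colon x\mapsto\lim x^{p^k}$ is a local homomorphism $\calO_j\ra\calO_{F'}$. The following two facts are immediate from the definitions:
\begin{itemize}
 \item modulo the maximal ideal of $\calO_{F'}$, we have $\rho_k=\psi_k\circ\pi_j$;
 \item if $k_j\ll k$, then $\psi_k$ factors through $\kappa_j$, and $\rho_k=\psi_k\circ\pi_j$ holds exactly.
\end{itemize}

\subsection{Bounded pairs}

Write $\calM$ as the image of an idempotent $e\in M_b(B^+(R))$. The Frobenius of $\calM$ has the form $m\mapsto\Phi\,\varphi(m)$ with $\Phi=e\Phi\varphi(e)$. Let $\Psi=\varphi(e)\Psi e$ be the matrix with $\Phi\Psi=e$ and $\Psi\Phi=\varphi(e)$. The isomorphism of Theorem~\ref{thm:input} and its inverse are given by matrices $J$ and $J'$ over $B^+(R)[t^{-1}]$ with
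\[
 J'J=1,\quad JJ'=e,\quad\Psi J=\varphi(J),\quad J'\Phi=\varphi(J').
\]
For $k\in\N^\calU$, set $e_k:=\varphi^k(e)(z)$, and define $\Phi_k,\Psi_k,J_k,J'_k$ in the same way. The norms of $e_k$, $\Phi_k$, and $\Psi_k$ are bounded by a real constant independent of $k$. We have $J_{k+1}=\Psi_kJ_k$ and $J_k=\Phi_kJ_{k+1}$, and similarly for $J'$.

Let $\ell_k\subset(C^\calU)^b$ be the image of the rank one matrix $\theta(\xi^nJ_k)$. Then $\ell_{k+1}=\theta(\Psi_k)\ell_k$. Write $\overline{\ell}_k\in\mathbb{P}^{b-1}(C')$ for its limit.

\begin{defn}
Let $k\geq 1$ and $g\in G(\Q_p)^\calU$. The pair $(k,g)$ is \emph{bounded} if $\lVert J_kg\rVert$ and $\lVert g^{-1}J'_k\rVert$ are finite. We say that $k$ is \emph{good} if some pair $(k,g)$ is bounded and $\overline{\ell}_k$ is $\Omega$-rational.
\end{defn}

The matrices $\lim\theta(\Psi_k)$ and $\lim\theta(\Phi_k)$ have entries in $\Omega$. Hence boundedness and goodness are unchanged when an ordinary integer is added to $k$.

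\begin{lem}\label{lem:limit of bounded pair}
Let $(k,g)$ be bounded and set $y':=\lim g^{-1}\pi_{\HT}(z)$. Then $\lim J_kg$ exists. It identifies $\calE_{y'}(V)$ with the vector bundle of $\calM^{(k)}$, and $\ell(y')$ with $\overline{\ell}_k$.
\end{lem}

\begin{proof}
For every integer $m\geq-1$, the number $\lvert J_kg\rvert_{p^m}=\lVert J_{k+m}g\rVert$ is finite, and likewise for $g^{-1}J'_k$. The denominators are bounded by a fixed power of $t$. By Lemma~\ref{lem:convergence}, both matrices have limits on all compact subintervals of $[1,\infty)$. Away from $t=0$, these limits are mutually inverse $\varphi$-equivariant isomorphisms between $V\otimes\calO$ and $\calM^{(k)}$. It remains to identify the lattice at $\infty$.

Choose a translate of the big cell by an element of $G(\overline{\Q}_p)$ that contains $y'$. Taking Teichm\"uller lifts of coordinates, we lift the points $g_i^{-1}\pi_{\HT}(z_i)$ to elements $u_i\in G(B_{\dR}^+)$. Modulo any fixed power of $\xi$, the matrices $u_i^{\pm1}$ are represented by sequences in $B^b$ with bounded denominators, and $\lim u_i$ is a lift of $y'$. The last assertion of Theorem~\ref{thm:input} says that
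\[
 J_kg\,u\,\mu(\xi)^{-1}\quad\text{and}\quad\mu(\xi)\,u^{-1}g^{-1}J'_k
\]
have entries in $B_{\dR}^+$. After clearing denominators, these are conditions of divisibility by a fixed power of $\xi$. They pass to the limit by Lemma~\ref{lem:convergence}, so the limit lattice is $\Xi_{y'}(V)$. In particular, $\lim\theta(\xi^nJ_kg)$ is nonzero, and its image is both $\ell(y')$ and $\overline{\ell}_k$.
\end{proof}

The pair $(1,1)$ is bounded, and $\lim J_1$ is defined over $\Omega_0$. Hence $k_0=1$ is good.

The point $y'$ in the lemma is a limit of $G(\Q_p)$-translates of the $y_i$, so Proposition~\ref{prop:degeneration} applies to it. Multiplying $g$ on the right by an element of $\calG(\Z_p)$ changes none of our norms. We may therefore always assume that $y'$ itself satisfies the conclusions of that proposition.

\subsection{Passing from one scale to the next}

Fix $j\leq s$. Let $N\geq1$ be a multiple of $h!$ such that $N\Sigma\subset X_\ast(A)$, and set $\Psi_{k,N}:=\Psi_{k+N-1}\cdots\Psi_k$. By the Dieudonn\'e--Manin classification, the isocrystal $\pi_j^\ast\calM$ over $\kappa_j$ has a basis on which $\varphi^N$ acts by $\Lambda^{-1}$, where
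\[
 \Lambda=\diag(p^{\lambda_1},\ldots,p^{\lambda_h}),\quad\lambda_1\leq\cdots\leq\lambda_h\ \text{integers}.
\]
The associated vector bundle has slopes $\lambda_1/N,\ldots,\lambda_h/N$. This basis and its dual are given by matrices $a$ and $a'$ over $W(\kappa_j)[p^{-1}]$ satisfying
\begin{equation}\label{eq:exact frame}
 a'a=1,\quad aa'=\pi_j(e),\quad\varphi^N(a')\,\pi_j\bigl(\varphi^{N-1}(\Psi)\cdots\Psi\bigr)=\Lambda a'.
\end{equation}

Let $\epsilon>0$ be a small real number. In this subsection, $O(\epsilon)$ denotes a quantity of norm at most a real constant times $\epsilon$, where the constant is independent of $\epsilon$, $k$, and $g$. We use $O(1)$ similarly.

Choose matrices whose entries are finite sums $\sum[x_m]p^m$ with $x_m\in\calO_j$ and whose reductions are within $\epsilon$ of $a$ and $a'$. Let $a_k$ and $a'_k$ be their images under $\varphi^k$. These are sequences of matrices over $B^b$. They are convergent for $k\leq k_{j+1}$, and their limits are defined over $\Omega^\flat$. Call such a $k$ \emph{regular} if $k+N\leq k_{j+1}$ and
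\[
 a_l,\ a'_l=O(1),\quad a'_la_l=1+O(\epsilon),\quad a_la'_l=e_l+O(\epsilon)\quad(l=k,\ k+N),
\]
\[
 a'_{k+N}\Psi_{k,N}=\Lambda a'_k+O(\epsilon).
\]
The constants here are fixed once and for all, large enough for the next lemma to hold. Regularity is thus an internal condition.

\begin{lem}\label{lem:regular}
There is $c\in\N$, depending on $\epsilon$, such that every $k$ with $k_j+c\leq k\ll k_{j+1}$ is regular. Moreover, for such $k$ there is an isomorphism of $\varphi^N$-modules
\[
 \alpha_k\colon\calM^{(k)}\cong\bigl(B^+(C')^h,\Lambda^{-1}\varphi^N\bigr)\quad\text{with}\quad\alpha_k=\lim a'_k+O(\epsilon).
\]
For $k-k_j\in\N$, we can take $\alpha_k=\varphi^{k-k_j}(\alpha_{k_j})$, with $\alpha_{k_j}$ independent of $\epsilon$.
\end{lem}

\begin{proof}
If $k_j\ll k$, then $\rho_k=\psi_k\circ\pi_j$. Regularity follows from \eqref{eq:exact frame} and \eqref{eq:norm of limit}, and we take $\alpha_k:=\psi_k(a')$.

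By Theorem~\ref{thm:phi modules}, $\calM^{(k_j)}$ is constant. Its reduction is a base change of $\pi_j^\ast\calM$, so an isomorphism $\alpha_{k_j}$ of the stated kind exists. The automorphisms of the reduction of the target are block diagonal matrices over $\Q_{p^N}$, and they lift. We may therefore assume that $\alpha_{k_j}$ reduces to the image of $a'$. The required estimates then hold for the reductions of the limits at $k_j$. By \eqref{eq:reduction}, they hold at $k_j+c$ for all large $c\in\N$.
\end{proof}

If $k$ is regular, then $a'_k$ maps the image of $e_k$ isomorphically onto $B_{[1,1]}^h$, with inverse $s_k:=e_ka_k(a'_ke_ka_k)^{-1}=O(1)$. Set
\[
 T_k:=a'_{k+N}\Psi_{k,N}s_k=(1+O(\epsilon))\Lambda,\qquad Q_k:=a'_kJ_k.
\]
Then $Q_{k+N}=T_kQ_k$. The pair $(k,g)$ is bounded if and only if
\[
 \delta(k,g):=\max\bigl\{\lVert Q_kg\rVert,\lVert(Q_kg)^{-1}\rVert\bigr\}
\]
is finite. The point of the next lemma is that its inequality holds in $\R^\calU$ with no error term, so that it can be iterated.

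\begin{lem}\label{lem:one step}
Let $\epsilon$ be sufficiently small and let $k$ be as in Lemma~\ref{lem:regular}. If $\delta(k,g)$ is finite, then $\delta(k+N,g')\leq\delta(k,g)$ for some $g'\in G(\Q_p)^\calU$.
\end{lem}

\begin{proof}
Let $y'$ and $\nu$ be given by Lemma~\ref{lem:limit of bounded pair} and Proposition~\ref{prop:degeneration}. Let $\nu_1,\ldots,\nu_h$ be the weights of $N\nu$ on the basis of $V$. The matrix $Q:=\alpha_k\cdot\lim J_kg$ defines an isomorphism of $\varphi^N$-modules from $\calE_{y'}(V)$ to a sum of line bundles of degrees $\lambda_1,\ldots,\lambda_h$. A semistable bundle has no nonzero map to a semistable bundle of smaller slope. By Proposition~\ref{prop:degeneration}(1), it follows that
\[
 Q_{lm}=0\ \text{ if }\lambda_l<\nu_m,\qquad(Q^{-1})_{ml}=0\ \text{ if }\nu_m<\lambda_l.
\]
We have $Q=(1+O(\epsilon))\lim Q_kg$. So the corresponding entries of $Q_kg$ and $(Q_kg)^{-1}$ are $O(\epsilon)\,\delta(k,g)$.

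Set $g':=g\cdot(N\nu)(p)^{-1}$. Up to the isometry $1+O(\epsilon)$, the matrix $Q_{k+N}g'$ is obtained from $Q_kg$ by multiplying the $(l,m)$-entry by $p^{\lambda_l-\nu_m}$. Entries with $\lambda_l\geq\nu_m$ do not grow. The others grow by a bounded factor, since $\Sigma$ is finite, and so remain at most $\delta(k,g)$ when $\epsilon$ is small. The same argument applies to the inverse, whose $(m,l)$-entry is multiplied by $p^{\nu_m-\lambda_l}$.
\end{proof}

\begin{prop}\label{prop:crossing}
Assume that $k_j$ is good.
\begin{enumerate}
 \item Every $k$ with $k_j\leq k\ll k_{j+1}$ is good.
 \item If $j<s$, then $k_{j+1}$ is good.
 \item If $j=s$, then $\lambda_1\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to consider indices $k\equiv k_j\bmod N$, and we do so throughout. Let $k^-=k_j+Nc$ with $c\in\N$ large in terms of $\epsilon$, and choose $g$ with $\delta(k^-,g)$ finite. Consider the following internal condition on $k\geq k^-$:
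\begin{equation}\label{eq:condition}
 \text{$k$ is regular, and $\delta(k,g')\leq\delta(k^-,g)$ for some $g'$}.
\end{equation}
By Lemmas~\ref{lem:regular} and \ref{lem:one step}, the least $k$ at which it fails, if there is one, does not satisfy $k\ll k_{j+1}$. Hence \eqref{eq:condition} holds on an interval $[k^-,k^+]$, where $k_{j+1}-k^+\in\N$ if $j<s$ and $k^+=\infty$ if $j=s$. This provides the bounded pairs in (1) and (2).

We next follow the line $\ell_k$. Choose generators $w_k\in\ell_k$ with $w_{k+N}=\theta(\Psi_{k,N})w_k$ and $\lVert w_{k_j}\rVert=1$, and set
\[
 x_k:=p^{-\lambda_1(k-k^-)/N}\,\theta(a'_k)w_k,\quad\text{so that}\quad x_{k+N}=p^{-\lambda_1}\theta(T_k)x_k.
\]
Let $\pr$ be the projection onto the coordinates $l$ with $\lambda_l=\lambda_1$. An isomorphism of vector bundles induces an isomorphism on the Harder--Narasimhan quotients of smallest slope. Proposition~\ref{prop:degeneration}(2) and Lemma~\ref{lem:limit of bounded pair} therefore show that the vector $x:=\theta(\alpha_{k_j})\lim w_{k_j}$ satisfies $\pr x\neq0$. By Lemma~\ref{lem:regular}, $\lim x_{k^-}=(1+O(\epsilon))\Lambda^cx$. For $c$ large, we get
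\[
 \lVert x_{k^-}-\pr x_{k^-}\rVert=O(\epsilon)\lVert x_{k^-}\rVert.
\]
The matrix $p^{-\lambda_1}\Lambda$ has norm one and fixes $\pr x_{k^-}$. By induction and the ultrametric inequality,
\begin{equation}\label{eq:tracking}
 \lVert x_k-\pr x_{k^-}\rVert=O(\epsilon)\lVert x_{k^-}\rVert\quad\text{and}\quad\lVert x_k\rVert=\lVert x_{k^-}\rVert\qquad(k^-\leq k\leq k^+).
\end{equation}

For a line $C'w\subset(C')^m$, define its distance to $\Omega$ as
\[
 \inf\bigl\{\lVert w-\zeta w'\rVert/\lVert w\rVert\bigm|\zeta\in C',\ w'\in\Omega^m\bigr\}.
\]
It vanishes exactly when the line is $\Omega$-rational. Let $D(k)$ be this distance for $\overline{\ell}_k$, and let $D_\epsilon(k)$ be the distance for the limit of the line spanned by $x_k$. For regular $k$, the two agree up to a factor $O(1)$, because the limits of $\theta(a'_k)$ and $\theta(s_k)$ are $\Omega$-rational and of norm $O(1)$. Since $k^-$ is good, the limit of the line spanned by $\pr x_{k^-}$ is $\Omega$-rational. Hence \eqref{eq:tracking} gives
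\begin{equation}\label{eq:distance}
 D(k)=O(\epsilon)\quad\text{for }k^-(\epsilon)\leq k\leq k^+(\epsilon).
\end{equation}
Any $k$ with $k_j\ll k\ll k_{j+1}$ lies in this range for every $\epsilon$. This proves (1).

For (2), fix one admissible value $\epsilon_0$. In the coordinates attached to $\epsilon_0$, the matrix $\lim p^{-\lambda_1}\theta(T_k)$ is $\Omega$-rational of norm one, and by \eqref{eq:tracking} it preserves norms on our line. Thus
\[
 D_{\epsilon_0}(k+N)\leq D_{\epsilon_0}(k)\quad\text{for }k^-(\epsilon_0)\leq k<k^+(\epsilon_0).
\]
For any smaller $\epsilon$, we may take $k^+(\epsilon)\leq k^+(\epsilon_0)$, and the difference is an ordinary integer. Finitely many applications of this inequality, together with \eqref{eq:distance}, give $D(k^+(\epsilon_0))=O(\epsilon)$. Letting $\epsilon\to0$ shows that $k^+(\epsilon_0)$ is good, and hence so is $k_{j+1}$.

For (3), note that the $y_i$ converge along $\calU$, in the Berkovich space of $\Fl$, to the point underlying $\lim y_i$. This point is basic by Lemma~\ref{lem:generic is basic}, so almost all $y_i$ are basic. For such $i$ the bundle $\calE_{y_i}(V)$ is trivial, as $G$ is adjoint. By Theorem~\ref{thm:phi modules}, $\calM_{z_i}$ has a basis of $\varphi$-invariant elements. For an invariant element $m$, the vector $\Psi_{k-1}\cdots\Psi_0m=\varphi^k(m)$ stays bounded as $k\to\infty$. Hence, for fixed $i$, the $i$-th component of $w_k$ is bounded in $k\in\N$. On the other hand, \eqref{eq:tracking} with $k^+=\infty$ shows that, for almost all $i$, its norm is at least a positive constant times $p^{-\lambda_1k/N}$ for all large $k$. Therefore $\lambda_1\geq0$.
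\end{proof}

\subsection{Proof of Theorem~\ref{thm:no generic limit}}

Since $k_0$ is good, Proposition~\ref{prop:crossing} shows that every $k\geq1$ is good. Take $k\gg k_s$ and a bounded pair $(k,g)$, with associated point $y'$ and cocharacter $\nu$. The slopes of $\calE_{y'}(V)$ are the numbers $\lambda_l/N$ for $j=s$. They are nonnegative by Proposition~\ref{prop:crossing}(3), and their sum is zero because $G$ is semisimple. Hence $\Lambda=1$ and $\nu=0$. By Proposition~\ref{prop:degeneration}(3), $y'$ is generic.

The trivialization $\alpha_k=\psi_k(a')$ is defined over $\Omega^\flat$. It differs by an element of $\GL_h(\Q_{p^N})$ from the trivialization given by a basis of $H^0(\calE_{y'}(V))$. Since $\overline{\ell}_k$ is $\Omega$-rational, so is the line
\[
 \ell(y')\subset H^0(\calE_{y'}(V))\otimes_{\Q_p}C'.
\]
Choose $\beta\colon\calE_{y'}\cong\calF_{C'}$ with $\calF$ defined over $C$. The bundle $\calF(V)$ is trivial, so all its global sections are defined over $C$. Thus $\beta(\ell(y'))$ is $\Omega$-rational, and Lemma~\ref{lem:descent} gives $y'\in\Fl(\Omega)$. By Lemma~\ref{lem:twists},
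\[
 n+1=\rk\Omega_{y'}\leq\rk\Omega\leq d+1.
\]
This proves Theorem~\ref{thm:no generic limit}.

\section{Applications: Hecke orbits on Shimura varieties}\label{section:applications}

\subsection{The basic locus}

Let $S$ be a Shimura variety of neat level for a datum $(\mathbf{G},\mathbf{X})$, and set $G:=\mathbf{G}^{\mathrm{ad}}_{\Q_p}$. The Shimura tower induces a torsor $S_\infty\ra S$ under a compact open subgroup of $G(\Q_p)$. It is de Rham by \cite[Theorem 1.2]{Liu-Zhu}, and $D_{\dR}(\mathbb{L}_V)$ is the automorphic filtered connection attached to $V$ by \cite[Theorem 1.2]{DLLZ}. Hence the torsor is of minuscule type, $\dim\Fl=\dim S$, and the Kodaira--Spencer map to the tangent bundle of the flag variety is an isomorphism.

Let $S^{\bas}\subset S(C)$ be the open set of points with basic Hodge--Tate periods. The two pullbacks of $\mathbb{L}_V$ along a Hecke correspondence are isomorphic, compatibly with tensor products. Therefore points in the same Hecke orbit have periods in the same $G(\Q_p)$-orbit, and $S^{\bas}$ is Hecke stable. At a basic classical point, the $(\varphi,N)$-module of $\mathbb{L}_V$ has all slopes zero. So its monodromy operator vanishes, and the stalk is potentially crystalline.

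\begin{lem}\label{lem:basic locus}
The set $S^{\bas}$ meets every connected component of $S_C$. Under the hypothesis of Theorem~\ref{thm:Hecke}, it is contained in a quasi-compact open subset of the analytification of $S_C$.
\end{lem}

\begin{proof}
There is a maximal $\Q$-torus $\mathbf{T}\subset\mathbf{G}^{\mathrm{ad}}$ that is anisotropic over both $\R$ and $\Q_p$ \cite[Theorem 6.21 and \S 7.1]{Platonov-Rapinchuk}. It defines special points of $S$. At such a point the $G$-bundle is induced from a $\mathbf{T}_{\Q_p}$-bundle, and it is basic since $\mathbf{T}_{\Q_p}$ has no nonzero cocharacter over $\Q_p$. Hecke correspondences act transitively on connected components, so the first assertion follows.

The $C$-points of a quasi-compact open subset form a closed set, and classical points are dense in $S^{\bas}$. It thus suffices to show that the potentially crystalline classical points lie in a quasi-compact open subset. Hecke correspondences and the map to the adjoint Shimura variety are finite, so this property depends only on the adjoint datum. It is trivial if $S$ is proper. If $S$ is of abelian type, we may assume that it is of Hodge type. The corresponding abelian varieties then have potentially good reduction \cite{Coleman-Iovita}, so the points map to integral points of a Siegel moduli space under a finite morphism. In general, for almost all $p$, the points in question are integral on the model constructed in \cite{BST}; see \cite[\S 7.8]{Madapusi-Youcis}.
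\end{proof}

\subsection{Proof of Theorem~\ref{thm:Hecke}}

We pass to the quotient of $G$ in Set-up~\ref{set-up:adjoint}. Suppose that $\HO(Z)$ is dense in a nonempty open subset of $S^{\bas}$, and choose a classical point $x$ of this subset.

We use a theorem of Shimizu \cite[Theorems 7.5 and 9.2, and the proof of the latter]{Shimizu}: a de Rham local system that is potentially crystalline at a classical point becomes horizontal crystalline on an affinoid neighborhood $U$ of that point, after a finite extension of the base field. This means that there is a single isocrystal $D$ such that $D_{\dR}(\mathbb{L}_V|_U)=\calO_U\otimes D$ and, on the universal profinite \'etale cover $\Spa(R,R^+)$ of $U$, there is a compatible $\varphi$-equivariant isomorphism
\[
 D\otimes B^+(R)[t^{-1}]\cong V\otimes B^+(R)[t^{-1}].
\]
As $x$ is basic, $D$ has slope zero. Set $H:=(D\otimes W(\overline{\mathbb{F}}_p)[p^{-1}])^{\varphi=1}$. At every geometric point $x'$ of $\Spa(R,R^+)$, we obtain $\calE_{\pi_{\HT}(x')}(V)\cong H\otimes\calO$, and $\ell(\pi_{\HT}(x'))$ is the last nonzero step of the Hodge filtration. The resulting map $U_C\ra\mathbb{P}(H_C)$ is an immersion at $x$, by the Kodaira--Spencer isomorphism. So $n$ of its affine coordinates form a local coordinate system at $x$.

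As in the proof of Theorem~\ref{thm:main}, choose $x_i\in\HO(Z)\cap U(C)$ such that the limits of these $n$ coordinates generate a field of rank $n+1$. Lift the $x_i$ to $\Spa(R,R^+)$ and set
\[
 y:=\lim\pi_{\HT}(x_i)=\pi_{\HT}(\lim x_i).
\]
The trivial bundle $\calE_y(V)$, its global sections, and the line $\ell(y)$ are all defined over $\Omega_y$. Hence $\Omega_y$ contains the limits of the coordinates, and $y$ is generic.

Each $x_i$ is a Hecke translate of a basic point of $Z$. By Lemma~\ref{lem:basic locus}, these points lie in one quasi-compact open subset of the analytification of $Z$. Theorem~\ref{thm:no generic limit} now gives $\dim Z\geq\dim S$, a contradiction. The last assertion of Theorem~\ref{thm:Hecke} follows from the first assertion of Lemma~\ref{lem:basic locus}.

\subsection{Proof of Corollary~\ref{cor:algebraic points}}

We may assume that the level is neat. Choose a prime $p$ to which Theorem~\ref{thm:Hecke} applies and an embedding $\overline{\Q}\subset C$. Fix a geometric component $S^\circ$ and a nonempty open set $U\subset S^\circ(C)$ disjoint from $\HO(Z)$. Choose a number field $E$ and a dominant rational map $f\colon S^\circ\dashrightarrow\mathbb{A}^n$ over $E$ that is \'etale at an $E$-rational point $x_0\in U$. Every point of $\mathbb{A}^n(E)$ close enough to $f(x_0)$ has a preimage in $U$, of degree at most $\deg f$ over $E$.

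Apply Hilbert's irreducibility theorem for $p$-adic Lie extensions \cite[\S 10.6]{Serre} to the local system $f_\ast\mathbb{L}_{\fkg}$ on an open subset of $\mathbb{A}^n$. The geometric monodromy group of $S^\circ$ is Zariski dense in $G=\mathbf{G}^{\mathrm{ad}}_{\Q_p}$. So, outside a thin subset of $\mathbb{A}^n(E)$, the Galois image at every preimage is Zariski dense in $G$. Such a preimage is Hodge generic, because at a point of a proper special subvariety an open subgroup of the Galois image lies in a proper algebraic subgroup. The complement of a thin set is $p$-adically dense in $\mathbb{A}^n(E)$. Hence the Hodge generic points of $U$ obtained in this way are Zariski dense in $S^\circ$. Repeating this for each of the finitely many components proves the corollary.

\end{document}
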